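\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\newcommand{\A}{\mathcal A}
\newcommand{\Hi}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\Sone}{\mathbb S^1}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Transmission of conformal nets]{Transmission of conformal nets through Jordan curves and the Weil--Petersson class}
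\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\gamma$ be an orientation-preserving homeomorphism of the circle and let $\A$ be a conformal net, that is, a chiral conformal field theory given by its local von Neumann algebras. We show that some unitary operator carries $\A(I)$ onto $\A(\gamma I)$ for all intervals $I$ if and only if $\gamma$ belongs to the Weil--Petersson class. Nothing is assumed about the regularity of $\gamma$, or about the action of the unitary on individual fields. Furthermore, every positive energy representation of the diffeomorphism group of the circle extends continuously to the Weil--Petersson group, and for an irreducible one no other homeomorphism can be reached by continuity.

It follows that a conformal net can be transmitted through a curve separating a compact Riemann surface precisely when the curve is a quasicircle whose Schiffer operator is Hilbert--Schmidt.
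\end{abstract}
\maketitle

\section{Introduction}
\subsection{Results and literature}

Let a Jordan curve $\Gamma$ cut a compact Riemann surface into two pieces $\Sigma_1$ and $\Sigma_2$. Each piece gives $\Gamma$ an analytic structure, and the two structures differ by a circle homeomorphism, the welding. E.~Schippers and W.~Staubach \cite{SS,SStrans} showed that the classical free field passes through $\Gamma$ whenever $\Gamma$ is a quasicircle. Harmonic functions of finite Dirichlet energy are transmitted boundedly from one side to the other, and the jump decomposition and the Schiffer operator $T(\Sigma_1,\Sigma_2)$ are isomorphisms on the appropriate subspaces.

One motivation for that theory is conformal field theory, in which surfaces are sewn along such curves. D.~Radnell, Schippers and Staubach \cite{RSS} have argued that the natural sewing maps for the quantum theory form a smaller class, the Weil--Petersson class $\WP$. It consists of the absolutely continuous homeomorphisms $\gamma$ with $\log\gamma'\in H^{1/2}$. Much of the evidence comes from free fields and determinant lines, for which the Schiffer operator $T(\Sigma_1,\Sigma_1)$ has to be Hilbert--Schmidt.

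In this paper we prove that $\WP$ is exactly the right class for every chiral conformal field theory, in the operator algebraic formulation. A conformal net assigns a von Neumann algebra $\A(I)$ to each interval of the circle. We show (Theorem \ref{th:main}) that for every such net and every orientation-preserving homeomorphism $\gamma$,
\[
 \gamma\in\WP\quad\Longleftrightarrow\quad
 \text{there is a unitary $V$ with } V\A(I)V^*=\A(\gamma I)\text{ for all }I .
\]
Thus the group of symmetries of the circle seen by the theory is the same for all theories. The implication from right to left needs only M\"obius covariance, and it is enough that $V$ exist locally.

We also show that every positive energy representation of the diffeomorphism group extends continuously to $\WP$ (Theorem \ref{th:extension}). For irreducible representations this extension is maximal (Corollary \ref{co:maximal}). On a Riemann surface, the copies of a net induced on $\Gamma$ by $\Sigma_1$ and $\Sigma_2$ are equivalent if and only if $\Gamma$ is a quasicircle and $T(\Sigma_1,\Sigma_1)$ is Hilbert--Schmidt (Theorem \ref{th:surface}). This is the quantum counterpart of the transmission theorem of Schippers and Staubach.

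For the free boson, one can ask when the particular automorphism induced by $u\mapsto u\circ\gamma$ is implemented by a unitary. By D.~Shale's theorem \cite{Shale} this is a Hilbert--Schmidt condition, which G.~Segal \cite{Segal} verified for diffeomorphisms. For quasisymmetric maps it is equivalent to membership in $\WP$, by work of S.~Nag and D.~Sullivan \cite{NS}, L.~Takhtajan and L.-P.~Teo \cite{TT}, and Y.~Shen \cite{ShenG}.

For general theories, the strongest earlier extension theorem known to us is that of S.~Carpi, S.~Del Vecchio, S.~Iovieno and Y.~Tanimoto \cite{CDIT}. It covers Sobolev diffeomorphisms of class $H^s$ with $s>3$. For vacuum representations of integer central charge, $s>2$ was reached in \cite{DIT}, where diffeomorphisms with a corner were also used to construct solitons. Our results cover every $s>3/2$, and show that some $C^{1,1/2}$ diffeomorphisms are not symmetries of any net.

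We end with a remark on the difficulty. The extension theorem is the short half of the paper, and rests on the quasi-invariance of $H^{1/2}$, which is the transmission theorem in the plane. The converse is harder because $\gamma$ does not determine $V$. In a loop group net, for instance, every gauge transformation implements the identity map, and these change the stress-energy tensor. So there is no given automorphism to which a theorem like Shale's could be applied. Instead we measure cross-ratios by the largest vacuum correlation between two intervals, a quantity which does not depend on $V$. We then show that measurements made at all scales are almost orthogonal in both of the states $\Omega$ and $V^*\Omega$, where $\Omega$ is the vacuum.

\subsection{Outline of the paper}
Section \ref{se:prelim} fixes notation and recalls the results we use. Section \ref{se:extension} contains the extension theorem. In Section \ref{se:states} we compare the two states on small intervals. In Section \ref{se:main} we construct the observables which detect $\gamma$, prove the characterization, and apply it to representations and to curves in Riemann surfaces.

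\section{Notations and Preliminaries}\label{se:prelim}
\subsection{Intervals and homeomorphisms}

An interval is a non-empty, non-dense open arc of $\Sone=\R/2\pi\mathbb Z$. Its length is $|I|$, and $\Lambda I$ is the concentric interval of length $\Lambda|I|$. Homeomorphisms preserve orientation, and $\Diff$ is the group of smooth diffeomorphisms. We lift homeomorphisms and short intervals to $\R$ when convenient.

Let $I=(x_1,x_2)$ and $J=(x_3,x_4)$ have disjoint closures, and put $z_k=e^{ix_k}$. Let $d=d(I,J)$ be the hyperbolic distance, in the unit disk, between the geodesics $z_1z_2$ and $z_3z_4$. Then
\begin{equation}\label{eq:cross}
 \coth^2\frac d2=\frac{|z_1-z_3||z_2-z_4|}{|z_1-z_4||z_2-z_3|},\qquad
 4e^{-d}\le\frac1{\sinh^2(d/2)}=\frac{|z_1-z_2||z_3-z_4|}{|z_1-z_4||z_2-z_3|}.
\end{equation}

If $\gamma$ is quasisymmetric, then for each $\eta>0$ there is an $\eta'>0$ such that, for every set $Z$ and all $x,y\in Z$,
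\begin{equation}\label{eq:qs}
 |x-y|\ge\eta\diam Z\quad\Longrightarrow\quad|\gamma x-\gamma y|\ge\eta'\diam\gamma Z .
\end{equation}
Call a family of intervals \emph{sparse} if there is an $M$ such that, for every $r$, an interval of length $r$ meets at most $M$ members with length in $[r,2r]$. Disjoint families are sparse, and so are quasisymmetric images of sparse families. Put
\[
 \kappa(I,J)=\frac{|I||J|}{(|I|+|J|+\dist(I,J))^2}.
\]

\begin{lemma}\label{le:schur}
On a sparse family the matrix $\kappa$ is bounded on $\ell^2$, with norm depending only on $M$.
\end{lemma}
\begin{proof}
The sum of $\kappa(I,J)$ over members $J$ with $r\le|J|\le2r$ is $O(|I|/(|I|+r))$. Summing over dyadic $r$ gives $\sum_J\kappa(I,J)|J|^{1/2}\lesssim|I|^{1/2}$, and Schur's test applies.
\end{proof}

A homeomorphism belongs to $\WP$ if it has a quasiconformal extension to the disk whose dilatation is square integrable for hyperbolic area. By Shen \cite{ShenWP}, this holds if and only if it is absolutely continuous and $\log\gamma'\in H^{1/2}$. Write $\|u\|_{1/2}^2=\sum|n||\hat u_n|^2$, and give $\WP$ the metric
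\[
 D(\gamma_0,\gamma_1)=\|\log\gamma_0'-\log\gamma_1'\|_{1/2}+\dist(\gamma_0(0),\gamma_1(0)).
\]
Convergence in $D$ implies uniform convergence, and $\Diff$ is dense. If $\gamma$ has a $K$-quasiconformal extension, then \cite{BA,NS}
\begin{equation}\label{eq:transmission}
 \|u\circ\gamma\|_{1/2}\le K^{1/2}\|u\|_{1/2}.
\end{equation}
The next lemma is essentially contained in \cite{TT,ShenWP}.

\begin{lemma}\label{le:WP}
If $\log\gamma'$ ranges over a compact subset of $H^{1/2}$ modulo constants, the maps $\gamma$ are uniformly quasisymmetric. Moreover $\WP$ is a topological group.
\end{lemma}
\begin{proof}
The first claim follows from the continuous embedding $H^{1/2}\subset\mathrm{VMO}$ and the John--Nirenberg inequality. These also show that the quasisymmetry constant tends to $1$ as $\|\log\gamma'\|_{1/2}\to0$.

Let $\gamma_n\to\gamma$ and $\phi_n=\gamma_n\gamma^{-1}$. Then $\log\phi_n'=(\log\gamma_n'-\log\gamma')\circ\gamma^{-1}\to0$. So the operators of composition with $\phi_n^{\pm1}$ have norms tending to $1$, by \eqref{eq:transmission}. They tend weakly to the identity, and hence strongly. Thus composition with $\gamma_n^{\pm1}$ tends strongly to composition with $\gamma^{\pm1}$. The chain rule now gives continuity of products and inverses.
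\end{proof}

\subsection{Nets and representations}

Hilbert spaces are separable and of dimension greater than one. A \emph{M\"obius covariant net} consists of von Neumann algebras $\A(I)$ on a Hilbert space $\Hi$, a continuous unitary representation $U$ of the M\"obius group of the circle, and a unit vector $\Omega$, such that:
\begin{itemize}
\item $\A(I)$ increases with $I$, and the algebras of disjoint intervals commute;
\item $\alpha_g=\operatorname{Ad}U(g)$ maps $\A(I)$ onto $\A(gI)$;
\item the generator $L_0$ of rotations is non-negative;
\item $\Omega$ spans the $U$-invariant vectors and is cyclic for the net.
\end{itemize}
It is a \emph{conformal net} if $U$ extends to a continuous projective unitary representation of $\Diff$ with the same covariance, and $U(\gamma)$ commutes with $\A(I)$ whenever $\gamma$ is the identity on $I$. Write $\omega=\langle\Omega,\cdot\,\Omega\rangle$.

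We use the following standard facts about M\"obius covariant nets \cite{BGL,GF,CKLW}. The operator $L_0$ has integer spectrum and kernel $\mathbb C\Omega$. The vector $\Omega$ is cyclic and separating for each $\A(I)$. The algebra $\A(I)$ is generated by the $\A(I_1)$ with $\overline{I_1}\subset I$, and $\bigcap_{I\ni x}\A(I)=\mathbb C$ for every $x$. If $\Delta_I$ is the modular operator of $(\A(I),\Omega)$, then $\Delta_I^{it}$ represents the M\"obius flow preserving $I$, with hyperbolic speed $2\pi$. The modular conjugation implements the reflection in the endpoints of $I$.

Let $S$ be the upper semicircle. Let $\tau_s$ be the hyperbolic translation through distance $s\ge0$ along the diameter from $-i$ to $i$. An identity of D.~Buchholz, C.~D'Antoni and R.~Longo \cite{BDL} states that
\begin{equation}\label{eq:BDL}
 \Delta_S^{1/4}U(\tau_s)A\Omega=e^{-sL_0}\Delta_S^{1/4}A\Omega,\qquad A\in\A(S).
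\end{equation}

\begin{definition}
A unitary $V$ \emph{implements} a homeomorphism $\gamma$ if $V\A(I)V^*=\A(\gamma I)$ for all $I$. We call $\gamma$ \emph{locally implemented} if every point lies in an interval $O$ for which some unitary satisfies this equation for all $I\subset O$.
\end{definition}

Consider a unitary module for the Virasoro algebra with central charge $c>0$, in which $L_0\ge0$ is diagonalizable and $e^{2\pi iL_0}$ is a scalar. Put $\Theta(f)=\sum\hat f_nL_n$ for a smooth vector field $f$. By \cite{GW,TL} the module integrates to a continuous homomorphism $U:\Diff\to PU(\Hi)$ with the following property. Let $\gamma_t$ be a smooth path with $\dot\gamma_t=f_t\circ\gamma_t$, and let $U_0$ be a unitary representing $U(\gamma_0)$. Then there are representatives $U_t$ of $U(\gamma_t)$ such that
\begin{equation}\label{eq:evolution}
 \tfrac d{dt}U_t\zeta=i\Theta(f_t)U_t\zeta\qquad\text{for all smooth vectors $\zeta$ of $L_0$}.
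\end{equation}
We call such a $U$ a \emph{positive energy representation}. This class contains the representation in any conformal net \cite{CKLW}. It also contains every non-trivial irreducible continuous projective representation with $L_0$ bounded below \cite{Carpi}; these are the highest weight representations $U_{c,h}$. Convergence in $PU(\Hi)$ means that suitable representatives converge strongly to a unitary.

\section{Extension of positive energy representations}\label{se:extension}

\begin{theorem}\label{th:extension}
Every positive energy representation $U$ extends uniquely to a continuous homomorphism $\WP\to PU(\Hi)$.
\end{theorem}
\begin{proof}
Let $L_0\xi=k\xi$. The vectors $L_n\xi$ are mutually orthogonal and vanish for $n>k$. Also
\[
 \|L_{-n}\xi\|^2=\|L_n\xi\|^2+\bigl(2nk+\tfrac c{12}(n^3-n)\bigr)\|\xi\|^2,\qquad n>0.
\]
This gives the familiar bound $\|\Theta(f)\xi\|\le C_\xi\|f\|_{H^{3/2}}$. Pairing \eqref{eq:evolution} with $\xi$, we get
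\begin{equation}\label{eq:length}
 \|U_1^*\xi-U_0^*\xi\|\le C_\xi\int_0^1\|f_t\|_{H^{3/2}}\,dt .
\end{equation}

Given $\gamma_0,\gamma_1\in\Diff$, let $u_j=\log\gamma_j'$. Define $\gamma_t$ by $\log\gamma_t'=(1-t)u_0+tu_1-b_t$, where the constant $b_t$ makes the integral of $\gamma_t'$ equal to $2\pi$, and let $\gamma_t(0)$ move at constant speed along the shorter arc. Then
\[
 f_t'\circ\gamma_t=u_1-u_0-\dot b_t,\qquad|f_t(\gamma_t(0))|=\dist(\gamma_0(0),\gamma_1(0)).
\]
By \eqref{eq:transmission}, $\|f_t\|_{H^{3/2}}\le C\,D(\gamma_0,\gamma_1)$, where $C$ depends only on the quasisymmetry constant of $\gamma_t$.

Now let $\gamma_n\in\Diff$ tend to $\gamma\in\WP$. By Lemma \ref{le:WP}, $\gamma_n^{-1}\to\gamma^{-1}$, and the paths joining any two of the $\gamma_n$, or any two of their inverses, are uniformly quasisymmetric. Pass to a subsequence with
\[
 \sum_n\bigl(D(\gamma_n,\gamma)+D(\gamma_n^{-1},\gamma^{-1})\bigr)<\infty .
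\]
By \eqref{eq:length} we can choose representatives $U_n$ successively so that $U_n^*\xi$ is a Cauchy sequence for every eigenvector $\xi$. Hence $U_n^*$ converges strongly. The same argument for the inverses shows that $\lambda_nU_n$ converges strongly for some phases $\lambda_n$. Along a further subsequence $\lambda_n$ converges. Then both $U_n$ and $U_n^*$ converge strongly, so the limit is unitary.

Interlacing two sequences which satisfy the summability condition shows that the limit in $PU(\Hi)$ depends only on $\gamma$. Therefore the full sequence $U(\gamma_n)$ converges, and $U$ extends by continuity. The extension is a homomorphism because $\WP$ is a topological group.
\end{proof}

\begin{lemma}\label{le:limit}
Let $\mathcal B(I)$ be an increasing family of von Neumann algebras, each generated by the $\mathcal B(I_1)$ with $\overline{I_1}\subset I$. Suppose that $V_n$ implements $\gamma_n$ on this family, that $V_n$ tends strongly to a unitary $V$, and that $\gamma_n$ tends uniformly to a homeomorphism $\gamma$. Then $V$ implements $\gamma$.
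\end{lemma}
\begin{proof}
If $\overline{I_1}\subset I$, then $\gamma_nI_1\subset\gamma I$ for large $n$, so $V\mathcal B(I_1)V^*\subset\mathcal B(\gamma I)$. Hence $V\mathcal B(I)V^*\subset\mathcal B(\gamma I)$. The inverses give the opposite inclusion.
\end{proof}

\section{Comparison of two vacuum states}\label{se:states}
\subsection{Assumptions}\label{se:assumptions}
The following are in force from here to the end of Section \ref{se:observables}.
\begin{itemize}
\item $\A$ is a M\"obius covariant net and $\gamma$ is locally implemented.
\item Finitely many intervals $O$, with their unitaries $V$, have been chosen to cover the circle. Every sufficiently short interval lies in one of them.
\item In any statement involving $V$, all intervals lie in a single $O$. We put $\Psi=V^*\Omega$ and $\psi=\langle\Psi,\cdot\,\Psi\rangle$.
\item Implied constants may depend on $\A$ and $\gamma$.
\end{itemize}
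Write $\Cov_\omega(A,B)=\omega(AB)-\omega(A)\omega(B)$ and $\Var_\omega A=\Cov_\omega(A,A)$, and likewise for $\psi$. Since $\Cov_\psi(A,B)=\Cov_\omega(VAV^*,VBV^*)$, every bound for $\Cov_\omega$ in terms of intervals holds for $\Cov_\psi$ with the intervals replaced by their images under $\gamma$.

\subsection{Correlations in the vacuum}
Let $\Phi(d)$ be the supremum of $\Cov_\omega(A,B)$ over self-adjoint contractions $A\in\A(I)$ and $B\in\A(J)$, where $d(I,J)=d$. By M\"obius covariance it depends only on $d$.

\begin{lemma}\label{le:Phi}
For $d,s>0$ we have $0<\Phi(d+s)\le e^{-s}\Phi(d)$. For self-adjoint $A\in\A(I)$ and $B\in\A(J)$,
\[
 |\Cov_\omega(A,B)|\le e^{-d(I,J)}(\Var_\omega A)^{1/2}(\Var_\omega B)^{1/2}.
\]
\end{lemma}
\begin{proof}
We may assume that $I=\tau_{d/2}S$ and that $J$ is its complex conjugate. Let $\mathcal J$ be the modular conjugation of $\A(S)$. Then $A=\alpha_{\tau_{d/2}}(A_1)$ and $B=\mathcal J\alpha_{\tau_{d/2}}(A_2)\mathcal J$ with $A_1,A_2\in\A(S)$ self-adjoint. Put $a_k=\Delta_S^{1/4}(A_k-\omega(A_k))\Omega$.

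For self-adjoint $X\in\A(S)$ we have $\mathcal JX\Omega=\Delta_S^{1/2}X\Omega$. This gives $\|a_k\|^2\le\Var_\omega A_k$ and, together with \eqref{eq:BDL},
\[
 \Cov_\omega(A,B)=\langle a_1,e^{-dL_0}a_2\rangle .
\]
Since $a_k\perp\Omega$ and $L_0\ge1$ on $\Omega^\perp$, the second claim follows. By the Cauchy--Schwarz inequality, $\Phi(d)=\sup\|e^{-dL_0/2}a_1\|^2$ over self-adjoint contractions $A_1$. This gives the first claim; the supremum is positive because $\Omega$ is cyclic for $\A(S)$.
\end{proof}

\begin{lemma}\label{le:decay}
Let $X'\in\A(P')$ be self-adjoint.
\begin{enumerate}
\item Let $I\cup J\subset P$ and $\dist(P',I\cup J)>0$. For self-adjoint $X\in\A(I)\vee\A(J)$,
\[
 |\Cov_\omega(X,X')|\lesssim\frac{|P||P'|}{\dist(P',I\cup J)^2}(\Var_\omega X)^{1/2}(\Var_\omega X')^{1/2}.
\]
\item If $\omega(X')=0$ and $|P'|\le r\le1$, then
\[
 |\langle\xi,X'\Omega\rangle|\lesssim\frac{|P'|}r\,\|X'\|\,\|(1+rL_0)^2\xi\|
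 \qquad\text{for all }\xi\in\operatorname{Dom}L_0^2.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take the component of $\Sone\setminus\overline{I\cup J}$ which contains $P'$. The complementary interval contains $I\cup J$ and has its endpoints in $\overline{I\cup J}$. Apply Lemma \ref{le:Phi} and \eqref{eq:cross} to this interval and $P'$.

For (2), let $\|X'\|=1$ and $G(t)=\langle X'\Omega,e^{itL_0}X'\Omega\rangle=\sum c_ne^{int}$. Here $c_n$ is the squared norm of the component of $X'\Omega$ with energy $n$, so $c_n=0$ for $n\le0$. By (1) and the bound $|G|\le1$, we have $|G(t)|\lesssim|P'|^2/t^2$ for $|t|\le\pi$. Thus for $n\ge1$
\[
 c_n=c_n+c_{-n}-2c_0=\frac1\pi\int_{-\pi}^\pi G(t)(\cos nt-1)\,dt\lesssim n|P'|^2 .
\]
Hence $\|(1+rL_0)^{-2}X'\Omega\|^2\lesssim|P'|^2\sum n(1+rn)^{-4}\lesssim|P'|^2/r^2$.
\end{proof}

\subsection{The distance between the states}
The Bures distance between $\omega$ and $\psi$ on $\A(I)$ is
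\[
 \eps(I)=\inf\{\|u\Psi-\Omega\|:u\in\A(I)'\text{ unitary}\}.
\]
It increases with $I$. Replacing $\Psi$ by $u\Psi$ does not change $\psi$ on $\A(I)$, so for self-adjoint $Y\in\A(I)$
\begin{equation}\label{eq:mean}
 |\psi(Y)-\omega(Y)|\le\eps(I)\bigl(\|Y\Omega\|+\|Y\Psi\|\bigr).
\end{equation}
A theorem of P.~Alberti \cite{Alberti} says that $\sup_u|\langle\Omega,u\Psi\rangle|^2=\inf_A\omega(A)\psi(A^{-1})$, where $A$ runs over the positive invertible elements of $\A(I)$. Equivalently,
\[
 \eps(I)^2=\sup_A\bigl(2-\omega(A)-\psi(A^{-1})\bigr).
\]

\begin{lemma}\label{le:test}
There is a self-adjoint contraction $B\in\A(I)$ with
\[
 \psi(B)-\omega(B)=\psi(B^2)+\omega(B^2)\ge\tfrac12\eps(I)^2 .
\]
Moreover $\eps(I)\to0$ uniformly as $|I|\to0$.
\end{lemma}
\begin{proof}
Choose $A$ with $2-\omega(A)-\psi(A^{-1})\ge\eps(I)^2/2$. Let $p\,dm$ and $q\,dm$ be its spectral measures in $\omega$ and $\psi$, normalized by $p+q=1$. Then $\omega(A)+\psi(A^{-1})\ge2\int\sqrt{pq}\,dm$, so
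\[
 \tfrac12\eps(I)^2\le\int(\sqrt p-\sqrt q)^2\,dm\le\int(q-p)^2\,dm .
\]
Take $B=(q-p)(A)$.

If intervals $I_n$ shrink to a point, every weak cluster point of the corresponding operators $B_n$ is a scalar. The states agree on scalars, so $\eps(I_n)\to0$.
\end{proof}

For an interval $J=(x,x+l)$ of $\R$, put
\[
 \gamma_J(s)=\frac{\gamma(x+ls)-\gamma(x)}{\gamma(x+l)-\gamma(x)}\quad(s\in\R),\qquad
 \beta(J)=\max_{0\le s\le1}|\gamma_J(s)-s| .
\]

\begin{proposition}\label{pr:symmetric}
As $|J|\to0$, $\gamma_J$ tends to the identity locally uniformly on $\R$. Consequently $\gamma$ is quasisymmetric. Moreover there is an $r_0>0$ such that
\begin{equation}\label{eq:holder}
 |\gamma J'|\le2^{-7j/8}|\gamma J|
\end{equation}
whenever $|J|\le r_0$ and $J'$ is one of the $2^j$ equal parts of $J$.
\end{proposition}
\begin{proof}
Let $|J_n|\to0$ and $h_n=\gamma_{J_n}$. Fix $s_1<s_2<s_3<s_4$. Let $K_n$ and $K_n'$ correspond to $(s_1,s_2)$ and $(s_3,s_4)$ under the affine map of $(0,1)$ onto $J_n$. Put $d_n=d(K_n,K_n')$ and $d_n'=d(\gamma K_n,\gamma K_n')$. The numbers $d_n$ have a finite positive limit.

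The largest $\psi$-covariance of self-adjoint contractions in $\A(K_n)$ and $\A(K_n')$ is $\Phi(d_n')$. So \eqref{eq:mean} and Lemma \ref{le:test} give $\Phi(d_n')-\Phi(d_n)\to0$. By Lemma \ref{le:Phi},
\[
 |\Phi(d_n')-\Phi(d_n)|\ge\Phi(d_n)\bigl(1-e^{-|d_n'-d_n|}\bigr),
\]
and $\Phi(d_n)$ is bounded below. Hence $d_n'-d_n\to0$. Short arcs and their chords are asymptotically equal, so the cross-ratios of the points $h_n(s_k)$ tend to those of the points $s_k$.

Since $h_n$ fixes $0$ and $1$, it follows that for $0<x<1$ and $s\notin[0,1]$
\[
 \frac{h_n(x)}{1-h_n(x)}\cdot\frac{h_n(s)-1}{h_n(s)}\longrightarrow\frac x{1-x}\cdot\frac{s-1}s .
\]
The second factor on the left is less than $1$ for $s>1$ and greater than $1$ for $s<0$. Letting $s\to\pm\infty$ shows that $h_n(x)\to x$. The same relation then gives $h_n(s)\to s$. By monotonicity the convergence is locally uniform.

In particular $\gamma_J(1/2)\to1/2$ uniformly. This implies quasisymmetry, and \eqref{eq:holder} follows by iteration.
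\end{proof}

\begin{proposition}\label{pr:additive}
For each $\eta>0$ there is a constant $C(\eta)$ with the following property. Suppose that $\eps(P)\le1/2$, and that intervals $I_j\subset P$ satisfy $\dist(I_j,I_k)\ge\eta\max(|I_j|,|I_k|)$ for $j\ne k$. Then
\[
 \sum_j\eps(I_j)^2\le C(\eta)\,\eps(P)^2 .
\]
\end{proposition}
\begin{proof}
We may assume that the family is finite. Take $B_j\in\A(I_j)$ from Lemma \ref{le:test}, and put
\[
 Y=\sum_j\bigl(B_j-\omega(B_j)\bigr),\qquad t=\psi(Y)=\sum_j\bigl(\psi(B_j^2)+\omega(B_j^2)\bigr).
\]
Lemmas \ref{le:decay}(1) and \ref{le:schur} give $\Var_\omega Y\le Ct$. Applied to the intervals $\gamma I_j$, with the help of \eqref{eq:qs}, they give $\Var_\psi Y\le Ct$. By \eqref{eq:mean}, $t\le\eps(P)(2\sqrt{Ct}+t)$. Hence $t\le16C\eps(P)^2$, while $\sum\eps(I_j)^2\le2t$.
\end{proof}

We also need to compare the two states on a product $XY$, where $Y$ is controlled only in mean square.

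\begin{lemma}\label{le:product}
Let $0<\eps=\eps(P)\le1/2$, and let $X,Y\in\A(P)$ be self-adjoint. Then
\[
 |\psi(XY)-\omega(XY)|\lesssim\frac{\|X\|+\|(\log\Delta_P)X\Omega\|}{\log(1/\eps)}\,\bigl(\|Y\Omega\|+\|Y\Psi\|\bigr).
\]
\end{lemma}
\begin{proof}
Put $\lambda=\log(1/\eps)$, and let $\Delta=\Delta_P$ and $\mathcal J$ be the modular objects of $\A(P)$. Fix a smooth function $0\le\varphi\le1$, supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Write
\[
 m(v)=\varphi(v/\lambda)e^{-v/2}=\int\check m(t)e^{itv}\,dt .
\]
Then $\|\check m\|_1\lesssim\|m\|_2+\|m'\|_2\lesssim e^{\lambda/2}$. Define
\[
 X'=\int\check m(t)\,\Delta^{it}\mathcal JX\mathcal J\Delta^{-it}\,dt\in\A(P)' .
\]
Since $\mathcal JX\Omega=\Delta^{1/2}X\Omega$, we have $X'\Omega=\varphi(\lambda^{-1}\log\Delta)X\Omega$. Therefore
\[
 \|X'\|\lesssim\eps^{-1/2}\|X\|,\qquad\|X\Omega-X'\Omega\|\le2\lambda^{-1}\|(\log\Delta)X\Omega\| .
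\]
Choose a unitary $u\in\A(P)'$ such that $\xi=u\Psi-\Omega$ has norm at most $2\eps$. Since $X'$ commutes with $Y$,
\[
 \psi(XY)-\omega(XY)=\langle X\xi,Yu\Psi\rangle+\langle X'Y\Omega,\xi\rangle+\langle X\Omega-X'\Omega,Y\xi\rangle .
\]
Now use $\|Yu\Psi\|=\|Y\Psi\|$, $\|Y\xi\|\le\|Y\Psi\|+\|Y\Omega\|$ and $\eps^{1/2}\lesssim1/\lambda$.
\end{proof}

\subsection{Attributions}
The decay of correlations in Lemma \ref{le:Phi} is a standard consequence of positivity of the energy; we took the route through \cite{BDL} because it also gives the quantitative monotonicity of $\Phi$. The observable in Lemma \ref{le:test} is the classical test for triangular discrimination. Proposition \ref{pr:additive} is modelled on S.~Kakutani's theorem on product measures \cite{Kakutani}. Approximating a vector by means of the commutant, as in Lemma \ref{le:product}, is a standard device of modular theory.

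Square sums of numbers like $\beta(J)$ appear among C.~Bishop's descriptions of the Weil--Petersson class \cite{Bishop}. Behind Section \ref{se:extension} is the homogeneous K\"ahler metric on quotients of $\Diff$ \cite{KY}, which Nag and A.~Verjovsky \cite{NV} identified with the Weil--Petersson metric.

\section{The characterization theorem and its consequences}\label{se:main}
\subsection{Dominant intervals}

We may assume that $\gamma$ is not a rotation, so that $\beta$ is not identically zero. Identify the interval $(x-y,x+y)\subset\R$ with the point $x+iy$, and let $\varrho$ be the hyperbolic distance in the upper half-plane. Then $e^{-\varrho(I,J)}\asymp\kappa(I,J)$, with distances measured in $\R$. Call $Q$ \emph{dominant} if
\[
 \beta(Q')\le\beta(Q)\,e^{\frac34\varrho(Q,Q')}\qquad\text{for all }Q'.
\]
By periodicity, a dominant interval of length at most $1$ satisfies
\begin{equation}\label{eq:lower}
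 \beta(Q)\gtrsim|Q|^{3/4}.
\end{equation}
For $0<r<1$, let $\mathcal N_r$ be a maximal set of dominant intervals of length less than $r$, with centres in $[0,2\pi)$ and mutual $\varrho$-distances at least $1$.

\begin{lemma}\label{le:criterion}
If $\sum_{Q\in\mathcal N_r}\beta(Q)^2<\infty$ for some $r$, then $\gamma\in\WP$.
\end{lemma}
\begin{proof}
Let $|J|<r$. Since $\beta$ is continuous and bounded by $1$, the function $Q\mapsto\beta(Q)e^{-\frac34\varrho(J,Q)}$ has a maximum, which is at least $\beta(J)$. By the triangle inequality a maximizer is dominant. It either has length at least $r$, or lies within distance $1$ of a $2\pi\mathbb Z$-translate of a member of $\mathcal N_r$. Hence
\[
 \beta(J)^2\lesssim(|J|/r)^{3/2}+\sum_{Q\in\mathcal N_r}\sum_{m\in\mathbb Z}\beta(Q)^2e^{-\frac32\varrho(J,Q+2\pi m)} .
\]
The function $e^{-\frac32\varrho}$ is integrable for hyperbolic area. So $\beta$ is square integrable for $dx\,dy/y^2$ on $0\le x<2\pi$, $0<y<r/2$.

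The Beurling--Ahlfors extension \cite{BA}
\[
 F(x+iy)=\frac12\int_{-1}^1\gamma(x+ty)\,dt+i\int_0^1\bigl(\gamma(x+ty)-\gamma(x-ty)\bigr)\,dt
\]
is quasiconformal, because $\gamma$ is quasisymmetric. It is linear in $\gamma$ and reproduces affine maps. On $J=(x-y,x+y)$, write $\gamma$ as an affine map of slope $\sigma=|\gamma J|/|J|$ plus an error of size at most $\beta(J)|\gamma J|$. Differentiating the formula gives $F_z=\sigma(1+O(\beta(J)))$ and $F_{\bar z}=O(\sigma\beta(J))$ at $x+iy$. Thus the dilatation is $O(\beta(J))$.

Finally $F(z+2\pi)=F(z)+2\pi$, so $F$ descends under $z\mapsto e^{iz}$ to a quasiconformal map of the disk. Its dilatation is square integrable for hyperbolic area.
\end{proof}

Near a dominant interval, $\gamma$ pushes some pair of intervals apart by an amount comparable to $\beta$. It is important that this pair can be chosen to avoid any prescribed finite set.

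\begin{lemma}\label{le:pair}
For each integer $N$ there are $a,r\in(0,1)$ and $\Lambda>1$ with the following property. Let $Q$ be dominant with $|Q|<r$, and let $E\subset\R$ have at most $N$ points. Then there are intervals $I,J\subset\Lambda Q$ such that $|I|$, $|J|$, $\dist(I,J)$ and $\dist(I\cup J,E)$ are at least $a|Q|$, and
\begin{equation}\label{eq:pair}
 d(\gamma I',\gamma J')\ge d(I',J')+a\beta(Q)
\end{equation}
whenever the endpoints of $I',J'$ are within $a|Q|/10$ of those of $I,J$.
\end{lemma}
\begin{proof}
Suppose that the claim fails for $Q_n$ and $E_n$, with $a=r=1/n$ and $\Lambda=n$. Rescale $Q_n$ to $(0,1)$, and put
\[
 h_n=\gamma_{Q_n},\qquad\beta_n=\beta(Q_n),\qquad f_n=(h_n-\mathrm{id})/\beta_n .
\]
By Proposition \ref{pr:symmetric}, $h_n\to\mathrm{id}$ and $\beta_n\to0$. By dominance, on any interval $K$ the function $f_n$ differs from its affine interpolant at the endpoints by at most
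\begin{equation}\label{eq:deviation}
 e^{\frac34\varrho((0,1),K)}\,|h_nK| .
\end{equation}

Fix $R>1$ and let $n$ be large. As $f_n(0)=f_n(1)=0$, \eqref{eq:deviation} shows that $f_n$ is uniformly bounded on $[-R,R]$. On each of the $2^j$ equal parts of $[-R,R]$, \eqref{eq:deviation} is at most $C_R2^{-j/8}$, by \eqref{eq:holder}. So the $f_n$ are equicontinuous there, and a subsequence tends locally uniformly to a continuous function $f$. We have $f(0)=f(1)=0$ and $\max_{[0,1]}|f|=1$, so $f$ is not affine. In the limit, \eqref{eq:deviation} gives $|f(2x)-2f(x)|\lesssim|x|^{7/4}$ for $|x|\ge1$. Summing over dyadic scales, $f(x)=O(|x|^{7/4})$ as $|x|\to\infty$.

We claim that some third divided difference $f[x_1,x_2,x_3,x_4]$ is negative. Otherwise, for $x_1<x_2<x_3$ and large $R$,
\[
 f[-R,x_2,x_3]\le f[x_1,x_2,x_3]\le f[x_1,x_2,R].
\]
Both outer terms tend to $0$ as $R\to\infty$, so $f$ would be affine.

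For $I=(x_1,x_2)$ and $J=(x_3,x_4)$ with $x_2<x_3$, put
\[
 D_f(I,J)=f[x_1,x_3]+f[x_2,x_4]-f[x_1,x_4]-f[x_2,x_3]=|I||J|\,f[x_1,x_2,x_3,x_4].
\]
This is continuous in the endpoints, and additive under subdivision of $I$ or of $J$. Along a further subsequence, each point of the rescaled sets $E_n$ converges or escapes to infinity. Start from a pair with $D_f<0$, subdivide at the finitely many limit points, and shrink slightly. We obtain a pair $I,J$ whose closures avoid the limit points, and a $b>0$ such that $D_f(I',J')\le-b$ for all nearby pairs.

Let
\[
 \ell(I',J')=\log\frac{(x_3-x_1)(x_4-x_2)}{(x_4-x_1)(x_3-x_2)},\qquad I'=(x_1,x_2),\quad J'=(x_3,x_4).
\]
Uniformly over the nearby pairs,
\[
 \ell(h_nI',h_nJ')-\ell(I',J')=\beta_n\bigl(D_f(I',J')+o(1)\bigr).
\]
Undo the rescaling. By \eqref{eq:cross}, replacing $\ell$ by $\log\coth^2(d/2)$ changes the left side by $O(|Q_n|^2+|\gamma Q_n|^2)$. This is $O(|Q_n|^{7/4})$ by \eqref{eq:holder}, hence $o(\beta_n)$ by \eqref{eq:lower}. The function $\log\coth^2(d/2)$ has negative derivative, and $d$ stays in a compact subset of $(0,\infty)$. So $\gamma$ increases $d$ by at least a fixed multiple of $\beta_n$. For large $n$ all the requirements of the lemma are met, which is a contradiction.
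\end{proof}

\subsection{Almost orthogonal observables}\label{se:observables}

Fix an integer $N\ge4C(1)$, with $C(1)$ as in Proposition \ref{pr:additive}, and take $a,r,\Lambda$ from Lemma \ref{le:pair}. Put
\[
 P_Q=2\Lambda Q,\qquad\delta_Q=a|Q|/10 .
\]
After decreasing $r$, we can split $\mathcal N_r$ into finitely many families, each with the following two properties.
\begin{enumerate}
\item[(a)] All the $P_Q$ lie in one interval $P_0\subset\R$, which has length at most $1$, projects into a single $O$, and satisfies $\eps(P_0)\le1/2$.
\item[(b)] If $Q'\ne Q$, $|Q'|\le|Q|$ and $\dist(P_Q,P_{Q'})<|Q|$, then $|P_{Q'}|\le\delta_Q$.
\end{enumerate}
Property (a) comes from Lemma \ref{le:test}. Property (b) holds once the mutual $\varrho$-distances are large enough, and a $1$-separated set is a finite union of sets with any prescribed separation. Fix one family $\mathcal N$, and put $\eps_Q=\eps(P_Q)$. The intervals $P_Q$ form a sparse family.

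Call an interval $K\subset P_Q$ \emph{heavy} if $|K|\le\delta_Q$ and $\eps(K)>\eps_Q/2$. Take a maximal collection of heavy intervals of length $\delta_Q$ with mutual distances at least $\delta_Q$. By Proposition \ref{pr:additive} it has at most $N$ members. Let $E$ be the set of their centres. Every heavy interval is contained in one of length $\delta_Q$, and so lies within $3\delta_Q$ of $E$.

Apply Lemma \ref{le:pair} to $Q$ and $E$ to obtain $I$ and $J$. Let $I_Q$ and $J_Q$ be their $\delta_Q$-neighbourhoods. For distinct $Q,Q'\in\mathcal N$, write
\[
 Q'\prec Q\quad\text{if}\quad|Q'|\le|Q|\ \text{ and }\ \dist(P_{Q'},I_Q\cup J_Q)<\delta_Q .
\]
In this case (b) shows that $P_{Q'}$ has length at most $\delta_Q$ and lies within $3\delta_Q$ of $I\cup J$. Since $\dist(I\cup J,E)\ge10\delta_Q$, it is not heavy. Thus
\begin{equation}\label{eq:halving}
 Q'\prec Q\quad\Longrightarrow\quad P_{Q'}\subset P_Q\ \text{ and }\ \eps_{Q'}\le\eps_Q/2 .
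\end{equation}

\begin{lemma}\label{le:X}
For each $Q\in\mathcal N$ there is a self-adjoint $X_Q\in\A(I_Q)\vee\A(J_Q)$ with $\omega(X_Q)=0$,
\begin{gather}
 \|X_Q\|+\|(\log\Delta_{P_Q})X_Q\Omega\|+\|(1+|Q|L_0)^2X_Q\Omega\|\lesssim1,\label{eq:smooth}\\
 \beta(Q)\lesssim|\psi(X_Q)|+\eps(I_Q)\,\eps_Q .\label{eq:detect}
\end{gather}
In particular $\eps_Q>0$.
\end{lemma}
\begin{proof}
Let $d=d(I,J)$. It is bounded above independently of $Q$, so $\Phi(d)\gtrsim1$. Choose self-adjoint contractions in $\A(I)$ and $\A(J)$ whose vacuum covariance is at least $e^{-a\beta(Q)/2}\Phi(d)$. Subtract their vacuum expectations, and call the results $A$ and $B$.

Let $x$ be the centre of $Q$, put $w=(1-|Q|)e^{ix}$, and define $g_Q$ by $g_Q^{-1}(z)=(z-w)/(1-\bar wz)$. Then $|(g_Q^{-1})'|\lesssim1/|Q|$ on the circle, and $|(g_Q^{-1})'|\asymp1/|Q|$ on $P_Q$. So there is a neighbourhood of the identity in the M\"obius group, independent of $Q$, such that for $g$ in it the map $\tilde g=g_Qgg_Q^{-1}$ moves points of $\Lambda Q$ by less than $\delta_Q$. Fix a smooth probability density $\chi$ compactly supported in this neighbourhood, and set
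\[
 X_Q=\int\chi(g)\,\alpha_{\tilde g}(AB)\,dg-\omega(AB).
\]
This operator is self-adjoint and has the required localization. Also $\omega(X_Q)=0$ and $\|X_Q\|\le8$.

We have $U(g_Q)^*X_Q\Omega=\int\chi(g)U(g)\xi\,dg$ for a vector $\xi$ with $\|\xi\|\le8$. On such vectors, first and second order derivatives along a bounded set of the Lie algebra are uniformly bounded. Conjugated by $g_Q^{-1}$, the rotation field multiplied by $|Q|$ stays in a bounded set. So does the generator of the flow preserving $P_Q$, since the endpoints of $g_Q^{-1}P_Q$ stay a definite distance apart. This proves \eqref{eq:smooth}.

For $g$ in the support of $\chi$, we have $d(\tilde gI,\tilde gJ)=d$. So \eqref{eq:pair} and Lemma \ref{le:Phi} give
\[
 \Cov_\psi(\alpha_{\tilde g}A,\alpha_{\tilde g}B)\le\Phi\bigl(d(\gamma\tilde gI,\gamma\tilde gJ)\bigr)\le e^{-a\beta(Q)}\Phi(d).
\]
By \eqref{eq:mean}, $|\psi(\alpha_{\tilde g}A)\,\psi(\alpha_{\tilde g}B)|\le16\,\eps(I_Q)\eps_Q$. Integrating in $g$,
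\[
 -\psi(X_Q)\ge\Phi(d)\bigl(e^{-a\beta(Q)/2}-e^{-a\beta(Q)}\bigr)-16\,\eps(I_Q)\eps_Q ,
\]
which gives \eqref{eq:detect}. Finally $|\psi(X_Q)|\lesssim\eps_Q$ and $\beta(Q)>0$, so $\eps_Q>0$.
\end{proof}

\begin{proposition}\label{pr:bessel}
For every finitely supported real sequence $k=(k_Q)_{Q\in\mathcal N}$, the operator $Y=\sum k_QX_Q$ satisfies
\[
 \|Y\Omega\|+\|Y\Psi\|\lesssim\|k\|_2 .
\]
\end{proposition}
\begin{proof}
Call distinct $Q,Q'$ \emph{unrelated} if neither $Q'\prec Q$ nor $Q\prec Q'$. If they are unrelated and $|Q'|\le|Q|$, then
\[
 \dist(P_{Q'},I_Q\cup J_Q)\gtrsim\diam(P_Q\cup P_{Q'}).
\]
By \eqref{eq:qs} the same holds for the images under $\gamma$. Lemma \ref{le:decay}(1) therefore gives
\begin{align}
 |\omega(X_QX_{Q'})|&\lesssim\kappa(P_Q,P_{Q'}),\label{eq:omega}\\
 |\Cov_\psi(X_Q,X_{Q'})|&\lesssim\kappa(\gamma P_Q,\gamma P_{Q'}).\label{eq:psi}
\end{align}
Both bounds are trivial for $Q=Q'$. If $Q'\prec Q$, then \eqref{eq:omega} still holds, by \eqref{eq:smooth} and Lemma \ref{le:decay}(2) with $r=|Q|$. So \eqref{eq:omega} holds for all pairs, and Lemma \ref{le:schur} gives $\|Y\Omega\|\lesssim\|k\|_2$.

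We turn to $\Psi$. Put $\lambda_Q=\log(1/\eps_Q)$. Suppose that $Q'\prec Q_1$ and $Q'\prec Q_2$, where $Q_1\ne Q_2$ and $|Q_2|\le|Q_1|$. Since $P_{Q'}\subset P_{Q_2}$, we have $Q_2\prec Q_1$. Thus, by \eqref{eq:halving}, if the intervals $Q\succ Q'$ are listed by decreasing length, the $m$-th has $\eps_Q\le2^{-m}$. Hence
\begin{equation}\label{eq:chain}
 \sum_{Q\succ Q'}\lambda_Q^{-2}\lesssim1\qquad\text{for every }Q'.
\end{equation}

Fix a finite subfamily of $\mathcal N$. Let $M<\infty$ be the least constant such that $\|Y\Psi\|\le M\|k\|_2$ for all real $k$ supported on it. Take such a $k$ with $\|k\|_2=1$, and expand $\Var_\psi Y$ as a double sum. The diagonal terms and the unrelated pairs contribute $O(1)$, by \eqref{eq:psi} and Lemma \ref{le:schur}. The remaining pairs contribute
\[
 2\operatorname{Re}\sum_Qk_Q\Cov_\psi(X_Q,Y_Q),\qquad Y_Q=\sum_{Q'\prec Q}k_{Q'}X_{Q'}\in\A(P_Q).
\]
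Put $n_Q^2=\sum_{Q'\prec Q}k_{Q'}^2$. Then $\|Y_Q\Omega\|+\|Y_Q\Psi\|\lesssim(1+M)n_Q$. Apply Lemma \ref{le:product} and \eqref{eq:smooth} to $\psi(X_QY_Q)$, and apply \eqref{eq:mean} to $\psi(Y_Q)$. We obtain
\[
 |\Cov_\psi(X_Q,Y_Q)|\le|\omega(X_QY_Q)|+C(1+M)\,n_Q/\lambda_Q .
\]
By \eqref{eq:omega} and Lemma \ref{le:schur}, $\sum|k_Q||\omega(X_QY_Q)|\lesssim1$. By \eqref{eq:chain},
\[
 \Bigl(\sum_Q|k_Q|\,n_Q/\lambda_Q\Bigr)^2\le\sum_Qn_Q^2\lambda_Q^{-2}=\sum_{Q'}k_{Q'}^2\sum_{Q\succ Q'}\lambda_Q^{-2}\lesssim1 .
\]
Thus $\Var_\psi Y\le C(1+M)$. Also $|\psi(Y)|\le(C+M)/2$, by \eqref{eq:mean} and (a). Since $\|Y\Psi\|^2=\Var_\psi Y+\psi(Y)^2$, taking the supremum over $k$ gives
\[
 M^2\le C(1+M)+\tfrac14(C+M)^2 .
\]
So $M$ is bounded independently of the finite subfamily.
\end{proof}

\begin{corollary}\label{co:sum}
We have $\sum_{Q\in\mathcal N}\beta(Q)^2<\infty$.
\end{corollary}
\begin{proof}
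By Proposition \ref{pr:bessel}, $|\sum k_Q\psi(X_Q)|\lesssim\|k\|_2$. Hence $\sum\psi(X_Q)^2<\infty$. In view of \eqref{eq:detect}, it remains to sum $\eps(I_Q)^2\eps_Q^2$.

Fix $j$ and consider those $Q$ with $2^{-j-1}<\eps_Q\le2^{-j}$. By \eqref{eq:halving} any two of them are unrelated. So their intervals $I_Q$ satisfy the hypothesis of Proposition \ref{pr:additive} in $P_0$, with a fixed $\eta$. Their contribution is therefore $O(4^{-j})$, which is summable in $j$.
\end{proof}

\subsection{The symmetries of a conformal net}

\begin{theorem}\label{th:main}
Let $\A$ be a conformal net and let $\gamma$ be an orientation-preserving homeomorphism of the circle. The following are equivalent.
\begin{enumerate}
\item $\gamma\in\WP$.
\item $\gamma$ is implemented by a unitary.
\item $\gamma$ is locally implemented.
\end{enumerate}
The implication from $(3)$ to $(1)$ holds for every M\"obius covariant net.
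\end{theorem}
\begin{proof}
Theorem \ref{th:extension}, Lemma \ref{le:limit} and the density of $\Diff$ show that (1) implies (2). Clearly (2) implies (3). Assume (3), so that the assumptions of Section \ref{se:assumptions} hold. Apply Corollary \ref{co:sum} to each of the finitely many families making up $\mathcal N_r$. Lemma \ref{le:criterion} then gives (1).
\end{proof}

\begin{corollary}\label{co:maximal}
Let $U$ be an irreducible positive energy representation and let $\gamma$ be a homeomorphism. There are diffeomorphisms $\gamma_n$ tending uniformly to $\gamma$, with $U(\gamma_n)$ convergent in $PU(\Hi)$, if and only if $\gamma\in\WP$.
\end{corollary}
\begin{proof}
Sufficiency follows from Theorem \ref{th:extension}. For necessity, write $U=U_{c,h}$. Let $\mathcal B_h(I)$ be generated by the representatives of $U_{c,h}(\phi)$, for $\phi$ compactly supported in $I$. By Lemma \ref{le:limit}, the limit $V$ implements $\gamma$ on $\mathcal B_h$.

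The family $\mathcal B_0$ is a conformal net, the Virasoro net \cite{Carpi}. By a theorem of M.~Weiner \cite{Weiner}, for each interval $O$ there is a unitary $W_O$ with $W_OU_{c,h}(\phi)W_O^*=U_{c,0}(\phi)$ projectively, for all $\phi$ supported in $O$. Then $W_{\gamma O}VW_O^*$ carries $\mathcal B_0(I)$ onto $\mathcal B_0(\gamma I)$ for all $I\subset O$. So $\gamma$ is locally implemented on $\mathcal B_0$, and Theorem \ref{th:main} applies.
\end{proof}

\begin{remark}
Diffeomorphisms of class $H^s$ with $s>3/2$, or of class $C^{1,\alpha}$ with $\alpha>1/2$, lie in $\WP$. On the other hand, let $\log\gamma'=\sum_n2^{-n/2}\cos(2^nx)+\text{const}$. Then $\gamma$ is a $C^{1,1/2}$ diffeomorphism which is not in $\WP$, so it is implemented in no M\"obius covariant net.
\end{remark}

\subsection{Transmission through curves in Riemann surfaces}\label{se:surfaces}

Let $R$ be a compact Riemann surface, and let $\Gamma$ be a Jordan curve separating it into $\Sigma_1$ and $\Sigma_2$. As in \cite{SS}, assume that $\Gamma$ is strip-cutting: a doubly-connected neighbourhood of $\Gamma$ admits a conformal chart $\zeta$ into $\mathbb C$. We arrange that the $\Sigma_1$ side is mapped into the interior $G$ of $\zeta(\Gamma)$. We call $\Gamma$ a \emph{Weil--Petersson quasicircle} if the welding of $\zeta(\Gamma)$ lies in $\WP$. A Jordan curve with quasisymmetric welding is a quasicircle, so the name is justified.

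Let $\phi_1$ map a one-sided collar of $\Gamma$ in $\Sigma_1$ conformally onto an annulus $\{\rho<|z|<1\}$. Let $\phi_2$ map a collar in $\Sigma_2$ onto $\{1<|z|<1/\rho\}$. Both are chosen so that they extend to homeomorphisms of $\Gamma$ onto the unit circle. Given a conformal net $\A$, the two sides induce nets $\A_k(I)=\A(\phi_kI)$ on the arcs of $\Gamma$.

The Schiffer operator $T(\Sigma_1,\Sigma_1)$ of \cite{SS} acts on anti-holomorphic $L^2$ one-forms on $\Sigma_1$. Its kernel is the holomorphic bidifferential $L_R-L_{\Sigma_1}$, where $L=-\frac1{\pi i}\partial_z\partial_wg$ and $g$ is Green's function of the surface indicated.

\begin{theorem}\label{th:surface}
For any conformal net $\A$, the following are equivalent.
\begin{enumerate}
\item There is a unitary $V$ with $V\A_1(I)V^*=\A_2(I)$ for all arcs $I\subset\Gamma$.
\item $\Gamma$ is a Weil--Petersson quasicircle.
\item $\Gamma$ is a quasicircle and $T(\Sigma_1,\Sigma_1)$ is Hilbert--Schmidt.
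\end{enumerate}
\end{theorem}
\begin{proof}
Let $F_1$ and $F_2$ be Riemann maps from the inside and outside of the unit circle onto the two sides of $\zeta(\Gamma)$. By Schwarz reflection, $\phi_k\circ\zeta^{-1}\circ F_k$ extends conformally across the circle. So $\phi_2\circ\phi_1^{-1}$ differs from the welding $F_2^{-1}\circ F_1$ by analytic diffeomorphisms on either side. Theorem \ref{th:main} now shows that (1) and (2) are equivalent.

For quasicircles in the sphere, the equivalence of (2) and (3) is due to Takhtajan and Teo \cite{TT} and Shen \cite{ShenG}. We reduce to that case. Since its kernel is holomorphic, the operator is Hilbert--Schmidt exactly when the kernel is square integrable.

The kernel $L_{\Sigma_1}$ is the restriction of the Schiffer kernel of the double of $\Sigma_1$. So $L_R-L_{\Sigma_1}$ is square integrable on the region where one variable lies in a compact subset of $\Sigma_1$. It is therefore enough to work on $C\times C$, for a thin collar $C$. The same applies to $L_{\overline{\mathbb C}}-L_G$.

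Now $L_R-\zeta^*L_{\overline{\mathbb C}}$ is holomorphic near $\Gamma\times\Gamma$, because the double poles cancel. In the coordinate $\phi_1$, the difference $L_{\Sigma_1}-\zeta^*L_G$ extends holomorphically to a neighbourhood of $\Sone\times\Sone$, by reflection and the same cancellation. Both differences are thus square integrable on $C\times C$. Hence $L_R-L_{\Sigma_1}$ is square integrable if and only if $L_{\overline{\mathbb C}}-L_G$ is.
\end{proof}

\end{document}
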